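\documentclass[a4paper,11pt]{article}

\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage[margin=2.7cm]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\head}[1]{\medskip\noindent\textbf{#1}}

\begin{document}

\title{Self-avoiding walk in a random environment:\\
existence of the quenched connective constant}
\author{Claude}
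\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $Z_n$ be the number of $n$-step self-avoiding walks from a given site on the infinite
cluster of supercritical bond percolation on $\Z^d$. Lacoin showed that
$\limsup_{n\to\infty}Z_n^{1/n}$ is almost surely constant. The existence of the limit was left
open, and is among Grimmett's selected problems in probability theory. We prove that the limit
exists for all $d\geq 2$ and all $p>p_c$, and that it is continuous in $p$.

More generally, we weight each walk by the product of i.i.d.\ conductances along its edges. We
show that the \emph{quenched Lyapunov exponent} exists when the edges of positive conductance
are supercritical and the upper tail satisfies a mild condition. For bounded conductances it is
the best growth rate offered by \emph{pockets} whose distance to the origin is small compared to
the time the walk spends in them. It is also the limit of the annealed exponents of order
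$\theta\downarrow0$, and upward deviations from it are exponentially unlikely. The lower bound
confines the walk to a succession of pockets. The upper bound decomposes an arbitrary walk into
groups of nearby bridges of similar length, which are decoupled by a concavity argument.

\medskip\noindent
{\it MSC 2020.} Primary 60K35, 82B41; Secondary 60K37, 82B43, 82B44.\\
{\it Key words and phrases.} Self-avoiding walk, percolation cluster, random conductances,
connective constant, Lyapunov exponents, confinement, greedy lattice paths.
\end{abstract}


\section{Introduction and main results}
\label{S1}

Self-avoiding walk on a diluted lattice is a basic model for a polymer in a porous medium; see
Barat and Chakrabarti~\cite{BC95} for the physics literature. On $\Z^d$, the exponential growth
rate of the number of walks exists by submultiplicativity (Madras and
Slade~\cite[Section 1.2]{MS93}). We show that it also exists on the supercritical percolation
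cluster, where that argument is not available.


\subsection{Self-avoiding walk with random conductances}
\label{S1.1}

Let $d\geq2$. Distances and diameters in $\Z^d$ refer to the supremum norm $\|\cdot\|$, and $x_1$
is the first coordinate of $x$. A \emph{path} is a finite nearest-neighbour sequence
$\gamma=(\gamma_0,\dots,\gamma_n)$, and $|\gamma|=n$ is its length. A \emph{walk} is a path whose
sites are distinct.

Attach to the edges of $\Z^d$ i.i.d.\ \emph{conductances} $\cK(e)$ with law $\nu$ on $[0,\infty)$.
Let $\cK(\gamma)$ be the product of the conductances along $\gamma$, and put
\begin{equation}
\label{Zdef}
Z_n(x,y)=\sum_{\substack{\text{walks }\gamma\colon x\to y\\ |\gamma|=n}}\cK(\gamma),
\qquad Z_n(x)=\sum_{y\in\Z^d}Z_n(x,y),\qquad Z_n=Z_n(0).
\end{equation}
With $p_c$ the threshold of bond percolation on $\Z^d$, our standing assumptions are
\begin{equation}
\label{ass}
{\rm(1)}\quad\nu\big((0,\infty)\big)>p_c,
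\qquad\qquad
{\rm(2)}\quad\int_0^\infty\nu\big((e^t,\infty)\big)^{1/d}\,dt<\infty.
\end{equation}
By (1), the edges of positive conductance almost surely have a unique infinite cluster, denoted
by $\cI$. If $x\notin\cI$, then $Z_n(x)=0$ for large $n$. Assumption (2) holds when
$\E[(\log^+\cK(e))^{d+\varepsilon}]<\infty$ for some $\varepsilon>0$.


\subsection{Choices of conductances}
\label{S1.2}

{\bf (I) Percolation:}
For $\nu=(1-p)\delta_0+p\delta_1$ with $p\in(p_c,1]$, the quantity $Z_n(x)$ counts the open
self-avoiding walks of length $n$ from $x$. This is the case of main interest.

\head{(II) Random energies:}
Let $X(e)$ be i.i.d.\ with values in $[-\infty,\infty)$, and let $\cK(e)=e^{\beta X(e)}$ with
$\beta>0$. For every $\beta$, \eqref{ass} is equivalent to
\begin{equation}
\label{assX}
\PP(X(e)>-\infty)>p_c,\qquad\int_0^\infty\PP(X(e)>t)^{1/d}\,dt<\infty.
\end{equation}

\head{(III) Greedy lattice paths:}
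The zero-temperature version of {\bf (II)} is $M_n(x)=\max_\gamma\sum_{e\in\gamma}X(e)$, where the
maximum is over the walks of length $n$ from $x$.


\subsection{Lyapunov exponents}
\label{S1.3}

Our main result is the existence of the \emph{quenched Lyapunov exponent}.

\begin{theorem}
\label{th:exist}
Assume \eqref{ass}. There is a non-random $\lambda_0=\lambda_0(\nu)\in\R$ such that, almost surely,
\begin{equation}
\lim_{n\to\infty}\frac1n\log Z_n(x)=\lambda_0\qquad\forall\,x\in\cI.
\end{equation}
\end{theorem}

We describe $\lambda_0$ in two ways. The first involves the \emph{annealed Lyapunov exponents}
\begin{equation}
\label{anndef}
\lambda_\theta=\lim_{n\to\infty}\frac1{\theta n}\log\E\big[Z_n^\theta\big],\qquad\theta\in(0,1].
\end{equation}
The second involves confined walks. A walk $\gamma$ of length $\ell\geq1$ is a \emph{bridge} in
direction $u\in\{\pm e_1,\dots,\pm e_d\}$ when
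$\gamma_0\cdot u\leq\gamma_t\cdot u\leq\gamma_\ell\cdot u$ for all $t$. Let $b_\ell(x,y)$ be the sum
of $\cK(\gamma)$ over the bridges in direction $e_1$ of length $\ell$ from $x$ to $y$. All of these
lie in the \emph{slab} $\{z\colon x_1\leq z_1\leq y_1\}$.

\begin{definition}
\label{def:pocket}
Let $a\in\R$. A triple $(x,y,\ell)$ is an $a$-pocket when $b_\ell(x,y)>e^{a\ell}$. The field $\cK$
clusters at level $a$ when, almost surely, there is a sequence of $a$-pockets along which
$\ell\to\infty$ and $\|x\|/\ell\to0$.
\end{definition}

\begin{theorem}
\label{th:prop}
Fix $B<\infty$, and let $\nu$ be a law on $[0,B]$ with $\nu((0,B])>p_c$.
\begin{itemize}
\item[{\rm(i)}] $\lambda_0=\sup\{a\in\R\colon\cK\text{ clusters at level }a\}$.
\item[{\rm(ii)}] For every $\eta>0$ there is a $c>0$ such that
$\PP(Z_n>e^{(\lambda_0+\eta)n})\leq e^{-cn}$ for all large $n$.
\item[{\rm(iii)}] The limits in \eqref{anndef} exist, and $\lambda_\theta\downarrow\lambda_0$ as
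$\theta\downarrow0$.
\item[{\rm(iv)}] On the set of such laws, $\nu\mapsto\lambda_0(\nu)$ is continuous under weak
convergence.
\end{itemize}
\end{theorem}

For {\bf (I)} and {\bf (III)} we obtain the following.

\begin{corollary}
\label{cor:perc}
For bond percolation on $\Z^d$ with $d\geq2$ and $p\in(p_c,1]$, there is a constant $\mu(p)$ such
that almost surely $Z_n(x)^{1/n}\to\mu(p)$ for every $x$ in the infinite cluster. The function
$p\mapsto\mu(p)$ is continuous on $(p_c,1]$.
\end{corollary}

\begin{corollary}
\label{cor:greedy}
Assume \eqref{assX}. Almost surely, for every $x\in\cI$, the ratio $M_n(x)/n$ converges to a finite
non-random constant that does not depend on $x$.
\end{corollary}


\subsection{Discussion and outline}
\label{S1.4}

{\bf 1.}
Lacoin~\cite{L14a} defined the quenched connective constant of the percolation cluster as
$\limsup_nZ_n^{1/n}$ and proved that it is non-random. He showed that it is strictly smaller than
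the annealed constant $p\mu(1)$ when $d=2$ and $p<1$~\cite{L14a}, and when $d$ is large and $p$ is
close to $p_c$~\cite{L14b}. Chino and Sakai~\cite{CS16} proved, for strictly positive conductances,
that the critical point of the quenched susceptibility is non-random, which is again a statement
about the $\limsup$. The question of convergence is posed for $d=2$ by
Grimmett~\cite[Section 2]{G22}. Corollary~\ref{cor:perc} answers it in every dimension and in the
whole supercritical phase.

\head{2.}
Our lower bound resembles those of Erhard, den Hollander and Maillard~\cite{EdHM16}, who study the
parabolic Anderson model with random conductances. Their lower bounds on Lyapunov exponents are
obtained by sending a random walk, in time $o(t)$, to a pocket of almost constant conductances and
confining it there. They prove that this strategy is optimal for the annealed exponents.
Definition~\ref{def:pocket} is modelled on their clustering property, and
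Theorem~\ref{th:prop}(i) on their supremum formula.

Self-avoidance accounts for two differences. For $p<1$, a fully open box within distance $n$ of the origin
has only $O(\log n)$ sites, so we define a pocket by the growth rate it offers. Moreover, the walk
uses up each pocket, so it has to pass through infinitely many of them.

\head{3.}
Cutting a walk in two only gives $Z_{n+m}\leq Z_n\max_{\|x\|\leq n}Z_m(x)$. The usual way to remove
the maximum is concentration of measure. Here the closing of one edge can destroy all walks, and a
detour around that edge may run into other parts of the walk. Our proof never repairs a walk
locally. It rests on a dichotomy for the probability $q_j$ that an $a$-pocket of length about $2^j$
starts in a given box of side $2^j$:
\begin{equation}
\label{dich}
\sum_jq_j=\infty\ \Longrightarrow\ \liminf_{n\to\infty}\frac{\log Z_n}n\geq a,
\qquad
\sum_jq_j<\infty\ \Longrightarrow\ \limsup_{n\to\infty}\frac{\log Z_n}n\leq a,
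\end{equation}
almost surely on $\{0\in\cI\}$.

The second implication is the delicate one, because a walk can search for rare pockets. Counting
routes suggests a bound of order $q_j^{1/d}$ for the fraction of time spent in pockets of scale
$2^j$, and this need not be summable. The main new ingredient, Proposition~\ref{prop:flock}, is that
every long walk consists almost entirely of large groups of bridges with similar lengths and
positions. The walk can search only once per group, while a fixed fraction of the bridges in a
group must be lucky for the group to matter. This replaces $q_j$ by an arbitrarily high power of
$q_j$.

\head{4.}
Several classical ideas enter. Lemma~\ref{lem:HW} is a variant of the bridge decomposition of
Hammersley and Welsh~\cite{HW62}. Lemma~\ref{lem:dec} combines the edge splitting of van den Berg
and Kesten~\cite{BK85} with Jensen's inequality; for related comparisons of directed polymers, see
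Junk~\cite{J20}. Fractional moments and coarse graining were applied to the present model
in~\cite{L14a}, and Theorem~\ref{th:prop}(iii) parallels a result of Comets and
Vargas~\cite{CV06} for directed polymers. The greedy selection of blocks in Section~\ref{S3.2}
follows the proof of the subadditive ergodic theorem by Katznelson and Weiss~\cite{KW82}.

\head{5.}
Laws of large numbers for greedy lattice paths with non-negative site weights are due to Gandolfi
and Kesten~\cite{GK94} and Martin~\cite{M02}, whose tail condition we use. Dembo, Gandolfi and
Kesten~\cite{DGK01} allow arbitrary negative tails for lattice animals. Chang and
Zheng~\cite{CZ22} treat paths under moment conditions on the negative part.
Corollary~\ref{cor:greedy}, which concerns edge weights, needs no such moments and allows the value
$-\infty$.

\head{6.}
By Theorem~\ref{th:prop}(ii), the growth rate is unchanged when the walk may choose the best
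starting point within distance $e^{o(n)}$ of the origin. By (iii), whenever the quenched and the
annealed connective constants differ, a fractional moment detects this. We do not determine for
which $d$ and $p$ they differ, and we obtain no rate of convergence.

\head{Outline.}
Sections~\ref{S2} and~\ref{S3} prove quantitative forms of the second and the first implication in
\eqref{dich}. Section~\ref{S4} deduces the main results. Appendix~\ref{SA} extends
Theorem~\ref{th:exist} from bounded to unbounded conductances, and Appendix~\ref{SB} derives the
percolation estimates needed in Section~\ref{S3}.


\section{Quenched Lyapunov exponent: preparatory facts, decomposition into flocks and upper bound}
\label{S2}

After three lemmas in Section~\ref{S2.1}, we decompose an arbitrary walk in Section~\ref{S2.2} and
estimate the total weight of the pieces in Section~\ref{S2.3}.

Multiplying all conductances by a constant shifts all exponents and levels by the logarithm of that
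constant. \emph{In Sections~\ref{S2} and~\ref{S3} we therefore assume that $0\leq\cK(e)\leq1$.} For
$a\in\R$, write
\begin{equation}
\label{wdef}
w(\gamma)=e^{-a|\gamma|}\cK(\gamma),\qquad A=|a|+\log(2d).
\end{equation}
The walks of length $\ell$ from a given site have total $w$-weight at most $e^{A\ell}$.


\subsection{Preparatory facts}
\label{S2.1}

A bridge or a pocket of length $\ell$ has \emph{class} $j\in\N_0$ when $2^j\leq\ell<2^{j+1}$. Define
\begin{equation}
\label{qdef}
q_j(a)=\PP\big(\text{there is an $a$-pocket $(x,y,\ell)$ of class $j$ with }x\in[0,2^j)^d\big).
\end{equation}

\begin{lemma}
\label{lem:BC}
The field $\cK$ clusters at level $a$ if and only if $\sum_jq_j(a)=\infty$.
\end{lemma}

\begin{proof}
An $a$-pocket of class $j$ with $\|x\|\leq\ell$ exists with probability at most $5^dq_j(a)$. If the
series converges, then almost surely there are only finitely many $a$-pockets with $\|x\|\leq\ell$.

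Suppose that it diverges. For $s\in\N$ and $j\geq s$, put
\begin{equation}
\label{Qdef}
\delta=2^{-s},\qquad r_j=\delta2^j,\qquad Q_j=3r_je_1+[0,r_j)^d.
\end{equation}
Since $[0,2^j)^d$ is a union of $\delta^{-d}$ translates of $Q_j$,
\begin{equation}
\label{Qprob}
\PP\big(\text{there is an $a$-pocket of class $j$ with }x\in Q_j\big)\geq\delta^dq_j(a).
\end{equation}
This event depends only on the edges in $\{3r_j\leq z_1\leq6\cdot2^j\}$. These regions are disjoint
when $j$ runs through a residue class modulo $s+4$, and the series diverges along one such class.
By the second Borel--Cantelli lemma, almost surely there are arbitrarily long $a$-pockets with
$\|x\|\leq4\delta\ell$. Now let $s\to\infty$.
\end{proof}

The next lemma allows us to treat disjoint parts of a walk as if they lived in independent
environments, even when they visit the same region.

\begin{lemma}
\label{lem:dec}
Let $\Gamma_1,\dots,\Gamma_k$ be finite sets of walks, and let $\Gamma$ be the set of
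$(\gamma^1,\dots,\gamma^k)\in\Gamma_1\times\dots\times\Gamma_k$ that are pairwise edge-disjoint.
For $\theta\in(0,1]$,
\begin{equation}
\label{dec}
\E\bigg[\Big(\sum_{\Gamma}\prod_{i=1}^kw(\gamma^i)\Big)^\theta\bigg]
\leq\prod_{i=1}^k\E\bigg[\Big(\sum_{\gamma\in\Gamma_i}w(\gamma)\Big)^\theta\bigg].
\end{equation}
\end{lemma}

\begin{proof}
Let $\cK,\cK_1,\dots,\cK_k$ be independent copies of the field. For a set $F$ of edges, let $S_F$
be the sum on the left of \eqref{dec}, modified so that $\gamma^i$ reads the conductances in $F$
from $\cK_i$ and all others from $\cK$. Take $e\notin F$, and condition on all variables attached to
the other edges. Each tuple in $\Gamma$ uses $e$ at most once. Hence there are
$c_0,\dots,c_k\geq0$ such that, with $c=c_1+\dots+c_k$,
\[
S_F=c_0+c\,\cK(e),\qquad S_{F\cup\{e\}}=c_0+\sum_{i=1}^kc_i\cK_i(e).
\]
The second expression is a convex combination of the variables $c_0+c\,\cK_i(e)$, each of which has
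the conditional law of $S_F$. By concavity, $\E[S_F^\theta]\leq\E[S_{F\cup\{e\}}^\theta]$. Start from
$F=\emptyset$ and add the finitely many relevant edges one at a time. At the end, drop the
disjointness constraint. The sum then factorises into $k$ independent sums.
\end{proof}

\begin{lemma}
\label{lem:HW}
Let $r>0$. Every walk can be cut into bridges of length at least $r$ and at most $2^d$ further
pieces, each of diameter less than $r$.
\end{lemma}

\begin{proof}
Let $f(t)=\gamma_t\cdot e_1$ for $0\leq t\leq n=|\gamma|$, and let $t_0$ maximise $f$. As long as the
oscillation of $f$ on $[t_i,n]$ is at least $r$, let $t_{i+1}$ be a minimiser of $f$ on $[t_i,n]$ if
$i$ is even, and a maximiser if $i$ is odd. Then $f(t_i)$ and $f(t_{i+1})$ are the two extreme values
of $f$ on $[t_i,n]$. So the piece between these times is a bridge of length at least $r$. Do the
same backwards from $t_0$. At most two pieces remain, and on each of them $f$ oscillates by less than
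$r$. Apply the procedure to these pieces with the second coordinate, and so on up to the $d$-th.
\end{proof}


\subsection{Decomposition into flocks}
\label{S2.2}

Given $M\in\N$ and $C\geq1$, a \emph{flock of class $j$} is a set of $M$ bridges of class $j$, in
arbitrary directions, whose starting points are within distance $C2^{j+1}$ of each other. The
following statement is deterministic. It is essential that $C$ does not depend on $j_0$.

\begin{proposition}
\label{prop:flock}
For all $\varepsilon\in(0,1)$ and $M\in\N$ there is a $C\geq1$ with the following property. For every
$j_0\in\N$ there are $j_1,n_0\in\N$ such that every walk of length $n\geq n_0$ contains edge-disjoint
bridges, of total length at least $(1-5\varepsilon)n$, that can be partitioned into flocks with
classes in $[j_0,j_1]$.
\end{proposition}

\begin{proof}
Choose an integer $S\geq4M/\varepsilon$ and a multiple $N$ of $S$ with
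$N\geq2^{d+1}S/\varepsilon$. Put $C=N^{2/\varepsilon^2}$. Given $j_0$, choose $h\in\N$ with
\begin{equation}
\label{hchoice}
N^{h/d}-1\geq C2^{j_0},
\end{equation}
and take $j_1,n_0$ with $2^{j_1}\geq N^{2h}$ and $n_0\geq N^{2h}/\varepsilon$. Cut the walk into
segments of length $N^{2h}$, discarding at most $\varepsilon n$ steps at the end. It suffices to
cover a fraction $1-4\varepsilon$ of each segment.

\head{Step 1: Balanced windows.}
For $0\leq i\leq h$, cut the segment into $N^i$ pieces of equal length, called \emph{windows} of depth
$i$. A window $W$ of depth $i<h$ has $N$ children of depth $i+1$. A child is \emph{small} when its
diameter is less than $\diam(W)/C$. We call $W$ \emph{balanced} when it has at most $\varepsilon N$
small children.

Let $U_i$ be the set of windows of depth $i$ that have no balanced strict ancestor, and put
\[
u_i=N^{-i}|U_i|,\qquad\Phi_i=N^{-i}\sum_{W\in U_i}\log\diam(W).
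\]
All terms in $\Phi_i$ are non-negative. The set $U_{i+1}$ consists of the children of the unbalanced
members of $U_i$, so $u_i$ is non-increasing. If $W$ is unbalanced, then the average of $\log\diam$
over its children is at most $\log\diam(W)-\varepsilon\log C$. Therefore
\[
\Phi_{i+1}\leq\Phi_i-\varepsilon u_{i+1}\log C,\qquad0\leq i<h.
\]
Summing over $i$, we get $h\varepsilon u_h\log C\leq\Phi_0\leq2h\log N$, i.e.,
$u_h\leq\varepsilon$. Thus the maximal balanced windows, which are edge-disjoint, cover at least a
fraction $1-\varepsilon$ of the segment.

\head{Step 2: Flocks in a balanced window.}
Let $W$ be a balanced window of length $m$ and diameter $D$, and put $r=D/C$. Self-avoidance gives
$(D+1)^d\geq m\geq N^h$, so that $r\geq2^{j_0}$ by \eqref{hchoice}. Cut $W$ into $S$ parts of equal
length and apply Lemma~\ref{lem:HW} to each part. This produces bridges with lengths in $[r,m/S]$,
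and at most $2^dS$ pieces of diameter less than $r$. A child of $W$ contained in such a piece is
small, and at most two further children share an edge with the piece. The total length of these
pieces is therefore at most
\[
\varepsilon m+2^dS\,\frac{2m}N\leq2\varepsilon m.
\]
In each class discard fewer than $M$ bridges, so that the number left is a multiple of $M$. The
discarded length is at most
\[
M\sum_{j\colon2^j\leq m/S}2^{j+1}\leq\frac{4Mm}S\leq\varepsilon m.
\]
Divide the remaining bridges of each class into groups of $M$. If class $j$ occurs, then
$j_0\leq j\leq j_1$ and $r<2^{j+1}$. Hence $D<C2^{j+1}$, and every group is a flock. These flocks
cover at least a fraction $1-3\varepsilon$ of $W$, which together with Step 1 proves the claim.
\end{proof}


\subsection{Proof of the upper bound}
\label{S2.3}

\begin{proposition}
\label{prop:upper}
Suppose that $\sum_jq_j(a)<\infty$. For every $\eta>0$ there is a $c>0$ such that
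$\PP(Z_n>e^{(a+\eta)n})\leq e^{-cn}$ for all large $n$.
\end{proposition}

\begin{proof}
Choose $\varepsilon\in(0,1)$ with $(6A+1)\varepsilon<\eta$, an integer
$M\geq2A(d+1)/\varepsilon$, and $C$ as in Proposition~\ref{prop:flock}. For $j\in\N$, put
\[
\bar q_j=q_j(a)+j^{-2},\qquad\theta_j=\frac{\log(1/\bar q_j)}{A2^{j+1}}.
\]
The sequence $\bar q_j$ is summable. For large $j$ we have $\bar q_j<1$ and
$0<\theta_j\leq2^{-j}\log j\leq1$.

\head{Step 1: One bridge.}
A \emph{cell} is a translate of $[0,2^j)^d$ by a vector in $2^j\Z^d$. Let $Y_j$ be the total
$w$-weight of the bridges of class $j$ that start in a given cell. There are at most
$P_j=2d\cdot2^{jd}\cdot2^{(j+2)d}\cdot2^j$ choices for the direction, the two endpoints and the
length. Each choice contributes at most $e^{A2^{j+1}}$ to $Y_j$. By \eqref{qdef} and lattice
symmetry, the probability that some choice contributes more than $1$ is at most $2dq_j(a)$. Since
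$P_j^{\theta_j}\to1$, we find for large $j$ that
\begin{equation}
\label{onebridge}
\E\big[Y_j^{\theta_j}\big]\leq P_j^{\theta_j}\big(1+2d\,q_j(a)/\bar q_j\big)\leq6d.
\end{equation}

\head{Step 2: All flocks of one class.}
For $n,k\in\N$, consider the sequences of $kM$ pairwise edge-disjoint bridges of class $j$ with the
following two properties.
\begin{itemize}
\item Each of the $k$ consecutive groups of $M$ bridges is a flock. Its first bridge is called the
\emph{leader}.
\item The starting points $x^{(1)},\dots,x^{(k)}$ of the leaders satisfy
$\sum_{i=1}^k\|x^{(i)}-x^{(i-1)}\|\leq n$, where $x^{(0)}=0$.
\end{itemize}
Let $T_j(k)$ be the sum, over these sequences, of the product of the $w$-weights, and put
$T_j(0)=1$. We estimate $T_j(k)$ under the condition
\begin{equation}
\label{many}
k\geq\bar q_j2^{-j}n.
\end{equation}

The \emph{skeleton} of a sequence is the list of the cells in which its bridges start. The cells of
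the leaders are indexed by $z^{(i)}=\lfloor2^{-j}x^{(i)}\rfloor$, and by \eqref{many},
\[
\sum_{i=1}^k\|z^{(i)}-z^{(i-1)}\|\leq2^{-j}n+k\leq2k/\bar q_j.
\]
The number of choices for these cells is therefore at most
\[
e^k\Big(\sum_{z\in\Z^d}e^{-\bar q_j\|z\|/2}\Big)^k\leq\big(c_d\,\bar q_j^{\,-d}\big)^k,
\]
with $c_d$ depending on $d$ only. Given the cell of its leader, each other bridge has at most
$(4C+3)^d$ possible cells. We use the subadditivity of $t\mapsto t^{\theta_j}$ to sum over the
skeletons, and apply Lemma~\ref{lem:dec} and \eqref{onebridge} to each skeleton. This gives
\[
\E\big[T_j(k)^{\theta_j}\big]\leq\big(C_1\,\bar q_j^{\,-d}\big)^k,
\qquad C_1=c_d\big(6d(4C+3)^d\big)^M.
\]
By Markov's inequality and the choice of $M$,
\begin{equation}
\label{markov}
\PP\big(T_j(k)>e^{\varepsilon kM2^j}\big)
\leq\Big(C_1\,\bar q_j^{\,\varepsilon M/(2A)-d}\Big)^k\leq(C_1\bar q_j)^k.
\end{equation}

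Now fix $j_0$ so large that the above estimates hold for all $j\geq j_0$, and that
\begin{equation}
\label{j0up}
\sup_{j\geq j_0}C_1\bar q_j\leq e^{-1},\qquad2M\sum_{j\geq j_0}\bar q_j\leq\varepsilon.
\end{equation}
Take $j_1,n_0$ from Proposition~\ref{prop:flock}. Let $\Omega_n$ be the event that
$T_j(k)\leq e^{\varepsilon kM2^j}$ for all $j\in[j_0,j_1]$ and all $k$ satisfying \eqref{many}. By
\eqref{markov},
\begin{equation}
\label{Omega}
\PP(\Omega_n^c)\leq2\sum_{j=j_0}^{j_1}\exp\big(-\bar q_j2^{-j}n\big),
\end{equation}
which is exponentially small in $n$.

\head{Step 3: Reassembling the walk.}
For each walk $\gamma$ of length $n\geq n_0$ from $0$, fix flocks as in
Proposition~\ref{prop:flock}. If the number of flocks of class $j$ violates \eqref{many}, then their
total length is at most $2M\bar q_jn$, and we discard them. Let $k_j$ be the number of flocks of class
$j$ that are retained. Then $\sum_jk_jM2^j\leq n$. By \eqref{j0up}, at most $6\varepsilon n$ steps lie
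outside the retained bridges. Record the directions of these steps, in order, as a word in $2d$
letters.

Let the leader of each flock be its earliest bridge, and list the flocks of class $j$ in the order
in which $\gamma$ meets their leaders. This yields one of the sequences counted in $T_j(k_j)$. These
sequences and the word determine $\gamma$. Indeed, from the current site follow the retained bridge
that starts there if there is one, and otherwise follow the next letter. This rule reproduces
$\gamma$ because no site is visited twice.

The conductances are at most $1$, so summing over the word costs at most a factor
$(n+1)e^{6A\varepsilon n}$. On $\Omega_n$ we have $\prod_jT_j(k_j)\leq e^{\varepsilon n}$ for each of
the at most $(n+1)^{j_1}$ possible vectors $(k_j)$. Hence, on $\Omega_n$,
\[
e^{-an}Z_n\leq(n+1)^{j_1+1}e^{(6A+1)\varepsilon n}.
\]
The right-hand side is at most $e^{\eta n}$ for large $n$, and \eqref{Omega} completes the proof.
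\end{proof}


\section{Quenched Lyapunov exponent: confinement to pockets and lower bound}
\label{S3}

Section~\ref{S3.1} states the lower bound as a finite-size criterion, together with the percolation
input. Section~\ref{S3.2} constructs the walks that realise it.


\subsection{A finite-size criterion}
\label{S3.1}

\begin{proposition}
\label{prop:lower}
Let $p\in(p_c,1)$, $\kappa\in(0,1]$, $a\in\R$ and $\eta>0$. There is a
$\Sigma=\Sigma(d,p,\kappa,a,\eta)<\infty$ with the following property. If $\nu$ is a law on $[0,1]$
with $\nu([\kappa,1])\geq p$ and $\sum_jq_j(a)>\Sigma$, then almost surely
\[
\liminf_{n\to\infty}\frac1n\log Z_n(x)\geq a-\eta\qquad\forall\,x\in\cI.
\]
\end{proposition}

The fact that $\Sigma$ does not depend on $\nu$ will give the lower semi-continuity of $\lambda_0$.

Declare each edge with $\cK(e)\geq\kappa$ to be \emph{strong}, independently with probability
$p/\nu([\kappa,1])$. The strong edges form a bond percolation with parameter $p$. Its infinite
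cluster $\cC$ is contained in $\cI$. The walk will use strong edges to travel between pockets.

\begin{lemma}
\label{lem:perc}
There are constants $\rho\in\N$ and $\alpha>0$, depending only on $d$ and $p$, and
translation-covariant functions $R(x)\in\N$ and $\pi(x)\in\cC$ of the strong edges, such that $R(0)$
has an exponentially decaying tail and the following hold.
\begin{itemize}
\item[{\rm(a)}] Almost surely $\|\pi(x)-x\|\leq R(x)$ for all $x$. Moreover, $\pi(x)=x$ whenever a
strong path joins $x$ to a site at distance at least $R(x)$.
\item[{\rm(b)}] Almost surely, for all $x,y$, a strong path of length at most
$\rho(\|x-y\|+R(x)+R(y))$ joins $\pi(x)$ to $\pi(y)$.
\item[{\rm(c)}] For all $y\in\Z^d$ and $r\in\N$, with probability at least $\alpha$ there is a strong
path of length at most $\rho r$ from $y$ to $\{z_1=y_1+r\}$ whose sites after the first lie in
$\{y_1<z_1\leq y_1+r\}$.
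\end{itemize}
\end{lemma}

The proof is in Appendix~\ref{SB}. We call a path as in (c) a \emph{right arm} of depth $r$ at $y$,
and its last site the \emph{tip}. \emph{Left arms} are defined by reflection.


\subsection{Proof of Proposition~\ref{prop:lower}}
\label{S3.2}

At any single scale a pocket may be unlikely to lie nearby. We show that, with high probability, one
lies nearby at \emph{some} scale from a finite list, and that such pockets can be strung along a
line.

\begin{proof}
{\bf Step 1: Constants.}
Choose $\delta=2^{-s}$ with $s\in\N$ such that
\begin{equation}
\label{deltachoice}
90\rho^2\delta\,(2A-\log\kappa)\leq\eta,
\end{equation}
and recall $r_j$ and $Q_j$ from \eqref{Qdef}. Put
\begin{gather*}
V=2^{s+4},\qquad\cV=\{v\in\Z^d\colon v_1\geq7,\ \|v\|\leq V\},\qquad
h_j=\lceil r_j^{2/3}\rceil,\qquad m_j=4\rho h_j,\\
\bar H=\rho^2\big(V+2\,\E[R(0)^2]^{1/2}\big)^2,\qquad\zeta=1/(4\bar H)<1/8.
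\end{gather*}
Choose $j_0\geq s$ so large that, for all $j\geq j_0$ and $t\geq r_{j_0}$,
\begin{equation}
\label{j0low}
\sqrt{(V+\rho+5)r_j}\leq h_j,\qquad2Vm_j\leq\zeta r_j,\qquad2\rho\big(V+2\sqrt{2Vt}\,\big)<t,
\end{equation}
and that the event
\[
G=\Big\{R(z)\leq\sqrt{r_{j_0}+\|z\|}\ \text{ for all }z\in\Z^d\Big\}
\]
has probability at least $1-\zeta$. The latter is possible by the tail bound on $R(0)$. Finally, put
\begin{equation}
\label{Sigma}
\Sigma=j_0+\alpha^{-2}\delta^{-d}(s+4)\,|\cV|\log(1/\zeta).
\end{equation}
None of these choices depends on $\nu$.

\head{Step 2: Accessible pockets.}
For $v\in\cV$ and $j\geq j_0$, call a triple $(x,y,\ell)$ with $2^j\leq\ell<2^{j+1}$ a
\emph{candidate} when $x\in Q_j$, $y\in Q_j+r_j(v-7e_1)$ and $x_1\leq y_1$. Every candidate satisfies
\begin{equation}
\label{geom}
3r_j\leq x_1\leq y_1<(v_1-3)r_j,\qquad\|x\|\leq4r_j,\qquad\|y-r_jv\|\leq4r_j.
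\end{equation}
Let $E^0_j(v)$ be the event that some candidate is an $a$-pocket. Every $a$-pocket of class $j$ with
$x\in Q_j$ is a candidate for some $v\in\cV$. Hence \eqref{Qprob} gives
$\sum_{v\in\cV}\PP(E_j^0(v))\geq\delta^dq_j(a)$.

Let $E_j(v)$ be the event that some candidate is an $a$-pocket with a left arm at $x$ and a right
arm at $y$, both of depth $r_j$. We claim that
\begin{equation}
\label{arms}
\PP(E_j(v))\geq\alpha^2\,\PP(E^0_j(v)).
\end{equation}
List the candidates so that $y_1$ is non-decreasing. The event that $(x,y,\ell)$ is the first
$a$-pocket in the list depends only on the edges inside $\{z_1\leq y_1\}$, so it is independent of
the existence of a right arm at $y$. Requiring a right arm therefore costs at most a factor
$\alpha$. Next, list the candidates so that $x_1$ is non-increasing. The event that $(x,y,\ell)$ is
the first $a$-pocket with a right arm depends only on the edges inside $\{z_1\geq x_1\}$, so it is
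independent of the existence of a left arm at $x$. This proves \eqref{arms}.

Since $\sum_{j\geq j_0}q_j(a)>\Sigma-j_0$, it follows from \eqref{Sigma} and \eqref{arms} that there
are a $v\in\cV$ and a finite set $\cJ$ of integers $j\geq j_0$, all congruent modulo $s+4$, such that
$\sum_{j\in\cJ}\PP(E_j(v))\geq\log(1/\zeta)$. Fix these. By \eqref{geom}, $E_j(v)$ depends only on
the edges inside $\{2r_j\leq z_1\leq Vr_j\}$. As $r_{j+s+4}=Vr_j$, the events $E_j(v)$, $j\in\cJ$,
are independent. Consequently,
\begin{equation}
\label{good}
\PP\Big(G\cap\bigcup_{j\in\cJ}E_j(v)\Big)\geq1-2\zeta.
\end{equation}
Call $k\in\Z$ \emph{good} when the translate of this event by $kv$ occurs. For each good $k$, select
a class $j\in\cJ$, a pocket and two arms that witness this.

\head{Step 3: Entering and leaving a pocket.}
For $l\in\Z$, let \emph{hop $l$} be a strong path from $\pi(lv)$ to $\pi((l+1)v)$ of length at most
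\[
H_l=\rho\big(V+R(lv)+R((l+1)v)\big).
\]
It exists by Lemma~\ref{lem:perc}(b), and stays within distance $2H_l$ of $lv$.

Suppose that $0$ is good, with selected class $j$ and pocket $(x,y,\ell)$. We establish three facts,
whose translates hold for every good $k$.
\begin{itemize}
\item[(A)] Hop $l$ lies in $\{z_1<x_1\}$ if $l<m_j$, and in $\{z_1>y_1\}$ if $l\geq r_j-m_j$.
\item[(B)] There is a strong \emph{entry path} from $\pi(m_jv)$ to $x$, of length at most
$22\rho^2r_j$, that lies in $\{0<z_1<x_1\}$ apart from its last site.
\item[(C)] There is a strong \emph{exit path} from $y$ to $\pi((r_j-m_j)v)$, of length at most
$22\rho^2r_j$, that lies in $\{y_1<z_1<r_jv_1\}$ apart from its first site.
\end{itemize}

For (A), put $t=r_j+|l|$. On $G$, both $R(lv)$ and $R((l+1)v)$ are at most $\sqrt{2Vt}$, so that
$2H_l<t$ by \eqref{j0low}. Since $2Vm_j\leq r_j$, we have $lv_1+t\leq3r_j$ when $l<m_j$, and
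$lv_1-t\geq(v_1-3)r_j$ when $l\geq r_j-m_j$. Now use \eqref{geom}.

For (B), let $u$ be the tip of the left arm. Then $u_1=x_1-r_j\geq m_jv_1$ and
$\|u-m_jv\|\leq(\rho+5)r_j$. Let $\Lambda$ be the smallest rectangular box containing $m_jv$ and $u$.
Its sites have norm at most $(V+\rho+4)r_j$, so $R\leq h_j$ on $\Lambda$ by $G$ and \eqref{j0low}. In
particular, $\pi(u)=u$ by Lemma~\ref{lem:perc}(a). Go from $m_jv$ to $u$ inside $\Lambda$ by at most
$(\rho+5)r_j/h_j+1$ jumps of size at most $h_j$, and apply Lemma~\ref{lem:perc}(b) to each jump. Each
jump yields a strong path of length at most $3\rho h_j$. Together they form a strong path from
$\pi(m_jv)$ to $u$ of length at most $3\rho(\rho+6)r_j\leq21\rho^2r_j$. This path stays within
distance $4\rho h_j=m_j$ of $\Lambda$, so its first coordinate stays in
\[
[\,m_jv_1-m_j,\ x_1-r_j+m_j\,]\subset(0,x_1).
\]
Appending the reversed arm proves (B).

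For (C), the tip $u'$ of the right arm satisfies $u'_1=y_1+r_j\leq(r_j-m_j)v_1$ and
$\|u'-(r_j-m_j)v\|\leq(\rho+5)r_j$. The box spanned by $u'$ and $(r_j-m_j)v$ again consists of sites
of norm at most $(V+\rho+4)r_j$, and the same construction applies.

\head{Step 4: Concatenation.}
Scan $\N_0$ from the left. If the current index $k$ is not good, then move to $k+1$. If it is good,
with selected class $j$, then call $[k,k+r_j)$ a \emph{block}, call $[k+m_j,k+r_j-m_j)$ its
\emph{core}, and move to $k+r_j$. Translation by $v$ is ergodic. Hence, almost surely,
\begin{equation}
\label{erg}
\lim_{k\to\infty}\frac1k\,\big|\{0\leq l<k\colon l\text{ is not good}\}\big|\leq2\zeta,
\qquad\lim_{k\to\infty}\frac1k\sum_{l=0}^{k-1}H_l^2\leq\bar H.
\end{equation}
In particular, there are infinitely many blocks. Each of them has a selected pocket.

Join the pockets of two successive blocks by the exit path of the first, the hops whose indices lie
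between the two cores, and the entry path of the second. By (A)--(C), this path lies strictly
between the slabs of the two pockets, apart from its endpoints. Erase its loops and call the result
a \emph{connector}.

Let $o\in\cI$, and take a path of positive conductances from $o$ to $\pi(0)$. Choose a block
$[k,k+r_j)$ so far out that the slab of its pocket lies strictly to the right of this path. Continue
the path with the hops $0\leq l<k+m_j$ and the entry path of that block, and erase loops. By (A) and
(B), we obtain a walk of positive weight from $o$ to the start of the pocket, whose other sites lie
to the left of the slab. From there on, alternate between pockets and connectors. The slabs are
disjoint and the connectors lie between them. Hence \emph{every} choice of one bridge in each pocket
results in a self-avoiding walk.

\head{Step 5: Counting.}
Let $k_i$ be the right endpoint of the $i$-th block, and let $L_i$ be the total length of the first
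$i$ pockets. Let $S_i$ be the total length of their entry and exit paths and of the hops
$0\leq l<k_i$ with $l$ outside the cores.

An index outside the blocks is not good, and the core of a block misses at most a fraction $\zeta$
of that block. By \eqref{erg}, at most $(3\zeta+o(1))k_i$ hops contribute to $S_i$. By
Cauchy--Schwarz, their total length is at most $((3\zeta\bar H)^{1/2}+o(1))k_i$, which is less than
$k_i$ for large $i$. The entry and exit paths contribute at most $44\rho^2k_i$. On the other hand,
for large $i$ the blocks cover at least half of $[0,k_i)$, and a block of size $r_j$ has a pocket of
length at least $r_j/\delta$. Thus $L_i\geq k_i/(2\delta)$, and
\begin{equation}
\label{waste}
S_i\leq45\rho^2k_i\leq90\rho^2\delta L_i\qquad\text{for large }i.
\end{equation}

Below, $O(1)$ denotes a random quantity that is bounded in $i$ and $n$. The walks from Step 4 all
reach the end of the $i$-th pocket at the same time $n_i$, and $|n_i-L_i|\leq S_i+O(1)$. A pocket of
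length $\ell$ contributes a factor at least $e^{a\ell}$, and a strong edge a factor at least $\kappa$.
Therefore
\[
\log Z_{n_i}(o)-an_i\geq-(|a|-\log\kappa)S_i-O(1).
\]
Let $n_{i-1}\leq n\leq n_i$. Since $\cJ$ is finite, the pockets have bounded length, so that
$n_i-n\leq S_i+O(1)$ and $L_i\leq n+O(1)$. Moreover,
$e^{-an_i}Z_{n_i}(o)\leq e^{A(n_i-n)}e^{-an}Z_n(o)$. With \eqref{waste} and \eqref{deltachoice}, we
arrive at
\[
\log Z_n(o)-an\geq-(2A-\log\kappa)S_i-O(1)\geq-\eta n-O(1).\qedhere
\]
\end{proof}


\section{Lyapunov exponents: existence, annealed approximation and continuity}
\label{S4}

Section~\ref{S4.1} combines the two bounds for bounded conductances. Section~\ref{S4.2} derives the
corollaries.


\subsection{Proof of Theorem~\ref{th:prop}, and of Theorem~\ref{th:exist} for bounded conductances}
\label{S4.1}

\begin{proof}
By scaling we may take $B=1$. Choose $\kappa>0$ and $p$ such that $\nu((\kappa,1])>p>p_c$.

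\head{Step 1: Existence, (i) and (ii).}
Each $q_j(a)$ is non-increasing in $a$. Define
\[
\lambda_0=\sup\Big\{a\in\R\colon\sum_jq_j(a)=\infty\Big\}.
\]
There are no $a$-pockets for $a\geq\log(2d)$, so $\lambda_0\leq\log(2d)$. With positive probability
$Z_n\geq\kappa^n$ for all $n$, so Proposition~\ref{prop:upper} shows that $\lambda_0\geq\log\kappa$.
Part (i) is now Lemma~\ref{lem:BC}, and part (ii) is Proposition~\ref{prop:upper}. By (ii), the
Borel--Cantelli lemma and translation invariance, almost surely
$\limsup_nn^{-1}\log Z_n(x)\leq\lambda_0$ for all $x$. The matching lower bound on $\cI$ follows from
Proposition~\ref{prop:lower} by letting $a\uparrow\lambda_0$ and $\eta\downarrow0$ along sequences.

\head{Step 2: Proof of (iii).}
Put $g_n(\theta)=\sum_y\E[Z_n(0,y)^\theta]>0$. Split a walk of length $n+m$ at time $n$. The
subadditivity of $t\mapsto t^\theta$ and Lemma~\ref{lem:dec} with $a=0$ give
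\[
\E\big[Z_{n+m}(0,z)^\theta\big]\leq\sum_y\E\big[Z_n(0,y)^\theta\big]\,\E\big[Z_m(y,z)^\theta\big],
\]
so that $g_{n+m}(\theta)\leq g_n(\theta)g_m(\theta)$. Since
$\E[Z_n^\theta]\leq g_n(\theta)\leq(2n+1)^d\,\E[Z_n^\theta]$, the limit in \eqref{anndef} exists and
equals
\begin{equation}
\label{inf}
\lambda_\theta=\inf_{n\in\N}\frac1{\theta n}\log g_n(\theta).
\end{equation}
By Jensen's inequality, $\lambda_\theta$ is non-decreasing in $\theta$. By Step 1 and
$\PP(0\in\cI)>0$, we have $\lambda_\theta\geq\lambda_0$. By (ii), for large $n$,
\[
\E[Z_n^\theta]\leq e^{\theta(\lambda_0+\eta)n}+(2d)^{\theta n}e^{-cn}.
\]
Hence $\lambda_\theta\leq\max\{\lambda_0+\eta,\ \log(2d)-c/\theta\}$. Let $\theta\downarrow0$ and then
$\eta\downarrow0$.

\head{Step 3: Proof of (iv).}
The quantity $g_n(\theta)$ is the expectation of a bounded continuous function of finitely many
conductances, so it is continuous in $\nu$. By (iii) and \eqref{inf}, $\lambda_0$ is an infimum of
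continuous functions of $\nu$, and hence is upper semi-continuous.

Let $\nu_i\to\nu$ weakly, $a<\lambda_0(\nu)$ and $\eta>0$, and take $\Sigma$ from
Proposition~\ref{prop:lower}. There is a $J$ such that $\sum_{j\leq J}q_j(a)>\Sigma$ under $\nu$. Each
$q_j(a)$ is the probability of an open set of configurations of finitely many conductances. By the
portmanteau theorem, for large $i$ the same inequality holds under $\nu_i$, and also
$\nu_i((\kappa,1])>p$. Proposition~\ref{prop:lower} then gives $\lambda_0(\nu_i)\geq a-\eta$. This
proves lower semi-continuity.
\end{proof}


\subsection{Proof of Corollaries~\ref{cor:perc}--\ref{cor:greedy}}
\label{S4.2}

\begin{proof}
Corollary~\ref{cor:perc} follows from Theorems~\ref{th:exist} and~\ref{th:prop}(iv), with
$\mu(p)=e^{\lambda_0}$. For Corollary~\ref{cor:greedy}, apply Theorem~\ref{th:exist} to
$\cK=e^{\beta X}$ and write $\lambda_0^\beta$ for the exponent. Since
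\[
M_n(x)\leq\beta^{-1}\log Z_n(x)\leq M_n(x)+n\beta^{-1}\log(2d),
\]
almost surely all limit points of $M_n(x)/n$, for all $x\in\cI$, lie in the non-random interval
$[\beta^{-1}(\lambda_0^\beta-\log(2d)),\ \beta^{-1}\lambda_0^\beta]$. Let $\beta\to\infty$ through the
integers.
\end{proof}


\appendix

\section{Reduction to bounded conductances}
\label{SA}

We complete the proof of Theorem~\ref{th:exist} with the following result of Martin~\cite{M02}. Let
$Y(x)$, $x\in\Z^d$, be i.i.d.\ and non-negative, with $I=\int_0^\infty\PP(Y(0)>t)^{1/d}\,dt<\infty$.
Let $N(n)$ be the maximum of $\sum_{x\in F}Y(x)$ over the connected sets $F$ of $n$ sites that
contain a given site. Then $N(n)/n$ converges almost surely to a constant that is at most $cI$, where
$c$ depends on $d$ only.

\begin{proof}
For $T\in\N$, let $Z_n^T(x)$ and $\lambda_0^T$ refer to the bounded conductances $\cK\wedge e^T$, which
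have the same cluster $\cI$. The variables
\[
Y(x)=\max_{1\leq i\leq d}\big(\log\cK(\{x,x+e_i\})-T\big)^+,\qquad x\in\Z^d,
\]
are i.i.d., and $\PP(Y(0)>t)\leq d\,\nu((e^{T+t},\infty))$. Each site of a walk belongs to at most two
of its edges. Hence, with $x$ as the given site,
\[
Z_n^T(x)\leq Z_n(x)\leq Z_n^T(x)\,e^{2N(n+1)}.
\]
By Section~\ref{S4.1}, almost surely all limit points of $n^{-1}\log Z_n(x)$, for all $x\in\cI$, lie
between $\lambda_0^T$ and
\[
\lambda_0^T+2c\,d^{1/d}\int_T^\infty\nu\big((e^t,\infty)\big)^{1/d}\,dt.
\]
By \eqref{ass}, the integral tends to $0$ as $T\to\infty$. So the limit exists, is finite, and equals
$\lim_{T\to\infty}\lambda_0^T$.
\end{proof}


\section{A percolation lemma}
\label{SB}

Here we prove Lemma~\ref{lem:perc}. Consider bond percolation on $\Z^d$, $d\geq2$, with
$p\in(p_c,1)$. Write $\cC$ for the infinite cluster, $D$ for the graph distance along open edges, and
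$B_r(x)=x+[-r,r]^d$. We use three known estimates. There are $c,C,\rho',\beta\in(0,\infty)$, depending
on $d$ and $p$, such that for all $y\in\Z^d$ and $r\in\N$:
\begin{itemize}
\item[(F1)] $\PP(\rho'\|y\|<D(0,y)<\infty)\leq Ce^{-c\|y\|}$ (Antal and
Pisztora~\cite[Theorem 1.1]{AP96}).
\item[(F2)] The probability that $0\notin\cC$ and $0$ is connected to a site at distance $r$ is at
most $Ce^{-cr}$ (Grimmett~\cite[Theorems 8.18 and 8.21]{G99}).
\item[(F3)] With probability at least $1-\exp(-cr^{d-1})$, the box $B_r(0)$ contains at least
$\beta r^{d-1}$ edge-disjoint open paths from its left face to its right face
(\cite[Theorem 7.68 and Lemma 11.22]{G99}).
\end{itemize}

\begin{proof}
Take an integer $\rho\geq\max\{10\rho',\,2d3^d/\beta\}$. Let $G_r(x)$ be the event that
\begin{itemize}
\item $B_r(x)$ meets $\cC$;
\item either $x\in\cC$, or $x$ is not connected to any site at distance $r$;
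\item $D(u,u')\leq\rho r$ for all $u,u'\in\cC\cap B_r(x)$.
\end{itemize}
Each condition fails with a probability that is exponentially small in $r$. For the second this is
(F2). For the first it follows from (F3), (F2) and a union bound over the starting point of a
crossing. For the third, apply the first to find a site $y\in\cC\cap B_r(x+3re_1)$. All pairs
$u\in B_r(x)$, $y\in B_r(x+3re_1)$ satisfy $r\leq\|u-y\|\leq5r$. By (F1) and a union bound, up to an
exponentially small probability all such pairs in $\cC$ satisfy $D(u,y)\leq5\rho'r$. The triangle
inequality then gives the third condition.

Let $R(x)$ be the least $r_0\in\N$ such that $G_r(x)$ holds for all integers $r\geq r_0$. It has an
exponentially decaying tail. Let $\pi(x)$ be the site of $\cC$ closest to $x$, with ties broken
lexicographically. Then (a) is immediate, and (b) follows from $G_r(x)$ with
$r=\|x-y\|+R(x)+R(y)$.

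For (c), consider the event in (F3), and start each crossing at its last visit to the left face. Its
first step is then in direction $e_1$, so edge-disjoint crossings have distinct starting points. The
box has at most $d(3r)^d$ edges, so at most $\beta r^{d-1}/2$ of the crossings are longer than
$\rho r$. Each of the others, stopped when it first reaches $\{z_1=0\}$, is a right arm of depth $r$.
The left face has at most $(3r)^{d-1}$ sites. Taking expectations and using translation invariance,
we obtain
\[
(3r)^{d-1}\,\PP(\text{there is a right arm of depth $r$ at }0)\geq(1-e^{-c})\,\beta r^{d-1}/2.
\]
This is (c), with $\alpha=(1-e^{-c})\beta/(2\cdot3^{d-1})$.
\end{proof}


\end{document}
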